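\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\eps}{\varepsilon}

\title{Extending Compact Group Actions to Semisimple Lie Groups}
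\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected semisimple Lie group with finite center, and $K$ a maximal compact subgroup. We prove that every smooth free action of $K$ on a closed manifold extends to a smooth action of $G$. For special linear groups we prove the same for multiaxial actions with at most $n-2$ axes. It follows that, for $n\geq 11$, every smooth action of $\SO(n)$ on a homotopy sphere of dimension less than $(n-1)^2/4$ extends to $\SL(n,\R)$. We also show that $\SL(3,\R)$, and hence $\SL(3,\Z)$, acts smoothly and faithfully on every exotic $7$-sphere. The actions are built from limits of conjugates of algebraic actions, which we transplant to the given manifold by a fiber product.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem in the program of Zimmer, see \cite{Zim}, is to determine which closed manifolds carry smooth actions of a higher rank simple Lie group $G$. Measurably, such actions are tightly constrained: by the theorem of Nevo and Zimmer, see \cite{NZ}, a stationary measure is either invariant or has a flag manifold $G/Q$ as a nontrivial factor. Arosemena Serrato asked in \cite{AS25} whether this alternative is visible in the manifold itself. He proved that it is for locally free actions of codimension one, under an ergodicity assumption, and later showed that all such actions are finitely covered by $G/\Gamma\times S^1$, see \cite{AS26}. Classification theorems for $\SL(n,\R)$ are likewise confined to a narrow range. They cover closed manifolds of dimension $n$, by Fisher and Melnick \cite{FM}; analytic actions up to dimension $2n-3$, by Son \cite{Son}; and analytic actions on spheres up to dimension $2n-2$, by Uchida \cite{U81}.

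The last three results start from the restriction of the action to a maximal compact subgroup $K$. Much is known about compact transformation groups, so the existence question for $G$ comes down to an extension problem: \emph{which smooth actions of $K$ are restrictions of smooth actions of $G$?} Not all of them are: Uchida found a linear action of $\SO(4)$ on $S^6$ with no extension to $\SL(4,\R)$, see \cite{U81}. In this paper we solve the extension problem for two large classes of actions, with no restriction on the dimension or the topology of the manifold.

\begin{theorem}\label{free}
Let $G$ be a connected, non-compact, semisimple Lie group with finite center, and $K\leq G$ a maximal compact subgroup. Every smooth free action of $K$ on a closed manifold $M$ extends to a smooth action of $G$ on $M$ with no invariant probability measure.
\end{theorem}

An equivariant map $M\to G/Q$ would reduce the structure group of the principal bundle $M\to M/K$ to $K\cap Q$. By Theorem \ref{free}, the absence of invariant measures places no condition at all on this bundle.

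Free actions require $\dim M\geq\dim K$. Below that dimension, the actions of the classical groups that have been studied most are the multiaxial ones, see \cite{Dav}. Let $\F$ be $\R$, $\C$ or $\mathbb H$. Let $\U_n$ be the group $\operatorname O(n)$, $\U(n)$ or $\operatorname{Sp}(n)$, respectively, and let $\SU_n=\U_n\cap\SL(n,\F)$.

\begin{definition}
Let $L_n$ denote either $\U_n$ or $\SU_n$. A smooth action of $L_n$ is \emph{$k$-axial} if the stabilizer of each point is conjugate to the standard subgroup $L_{n-j}$ for some $0\leq j\leq k$, and the slice representation there is the sum of $k-j$ copies of $\F^{n-j}$ and a trivial representation.
\end{definition}

\begin{theorem}\label{axial}
Let $n\geq2$. Suppose a closed manifold $M$ has a $k$-axial action of $\U_n$ with $k\leq n$, or of $\SU_n$ with $k\leq n-2$. Then the action of $\SU_n$ extends to a smooth action of $\SL(n,\F)$ on $M$.
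\end{theorem}

Together with a theorem of W.-C. Hsiang and W.-Y. Hsiang, this settles the extension problem on homotopy spheres in a range of dimensions that is quadratic in $n$.

\begin{corollary}\label{spheres}
Let $n\geq 11$, and let $\Sigma$ be a homotopy sphere of dimension $m<(n-1)^2/4$. Every smooth action of $\SO(n)$ on $\Sigma$ extends to a smooth action of $\SL(n,\R)$. In particular, $\Sigma$ has a nontrivial smooth action of $\SL(n,\R)$ if and only if it has one of $\SO(n)$.
\end{corollary}

Exotic spheres appear in the first dimension beyond the classification results above.

\begin{corollary}\label{exotic}
Let $n\geq3$ be odd. Then $\SL(n,\R)$, and hence each of its lattices, acts smoothly and faithfully on the Kervaire sphere of dimension $2n-1$, and on every homotopy $(2n+1)$-sphere that bounds a parallelizable manifold. In particular, $\SL(3,\Z)$ acts smoothly and faithfully on every homotopy $7$-sphere.
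\end{corollary}

The Kervaire sphere here is exotic whenever $n+1$ is not a power of $2$, see \cite{Bro}.

The closest earlier work we know concerns a single action. Uchida asked in \cite{U85} whether the irreducible action of $\SO(3)$ on $S^4$ extends differentiably to $\SL(3,\R)$, and Kuroki gave a construction of a smooth extension in \cite{Kur}. This is the case $G=\SL(3,\R)$ of Example \ref{example} below. Gluing actions along invariant hypersurfaces is a familiar source of examples, see \cite{KL}, \cite{Stu} and \cite{FM}, and for $k=1$ our construction is of this kind. In general many hypersurfaces meet, in the pattern of the faces of the maximal Satake compactification \cite{Sat}. The use of a Weyl invariant polytope to organize them is inspired by Woodward's nonabelian symplectic cut \cite{Woo}. The description of a multiaxial manifold as a pullback of a linear model is a version of the one given by Davis \cite{Dav}.

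\begin{remark}
Our constructions use flat functions, and say nothing about real analytic or volume preserving extensions. We do not classify the extensions of a given action, and the extension problem for arbitrary stabilizers remains open.
\end{remark}

\subsection{Outline of the proof}

Let $\g=\mathfrak k\oplus\p$ be the Cartan decomposition, so that $G=K\exp\p$. In Section \ref{model1} we fix a convex neighborhood $\mathcal U$ of a compact convex body in $\p$, and maps $\Lambda_\eps:\mathcal U\to\p$ which stretch the boundary of the body more and more as $\eps\to0$. We pull back the action of $G$ on itself by $(g,x)\mapsto g\exp\Lambda_\eps(x)$. The maps diverge, but the pulled back vector fields converge smoothly, see Proposition \ref{modelprop1}. The limit has a first integral $c:\mathcal U\to\p$, which is a limit of diffeomorphisms $c_t$.

In Section \ref{ext1} we choose a generic $K$-equivariant map $\sigma:M\to\p$ and consider the manifolds
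\[
M_t=\{(x,m):c_t(x)=\sigma(m)\},\qquad 0\leq t\leq 1.
\]
The manifold $M_1$ is $M$. The manifold $M_0$ carries an action of $G$, because $c$ is a first integral. Transversality shows that the two are $K$-equivariantly diffeomorphic.

Sections \ref{model2} and \ref{ext2} follow the same plan, starting from the linear action on $n\times k$ matrices. The role of $\sigma$ is played by a field of Hermitian forms on the orbit space. The corollaries are proved in Section \ref{secspheres}.

\section{Preliminaries}

Throughout, smooth means $C^\infty$.

\subsection{Infinitesimal actions}

An \emph{infinitesimal action} of $\g$ on a manifold is a linear map $Y\mapsto Y^\#$ from $\g$ to smooth vector fields, with $[Y^\#,Z^\#]=-[Y,Z]^\#$. Infinitesimal actions pull back under local diffeomorphisms, and are preserved by locally smooth limits.

\begin{lemma}\label{integrate}
Let $G$ be a connected Lie group with maximal compact subgroup $K$. Suppose $K$ acts on a closed manifold, and its generating vector fields extend to an infinitesimal action of $\g$. Then the action extends to $G$.
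\end{lemma}

\begin{proof}
The infinitesimal action integrates to the universal cover $\tilde G$. Since $K\hookrightarrow G$ is a homotopy equivalence, the preimage of $K$ in $\tilde G$ is connected, so it acts through the given action of $K$. It contains the kernel of $\tilde G\to G$, which therefore acts trivially.
\end{proof}

\begin{lemma}\label{ehresmann}
Let a compact Lie group act on a compact manifold $\mathcal M$, and let $t:\mathcal M\to[0,1]$ be an invariant submersion with $\partial\mathcal M=t^{-1}\{0,1\}$. Then $t^{-1}(0)$ and $t^{-1}(1)$ are equivariantly diffeomorphic.
\end{lemma}

\begin{proof}
Average a vector field $V$ with $dt(V)=1$, and follow its flow.
\end{proof}

\subsection{Two convexity lemmas}

\begin{lemma}\label{convex}
Let $\Omega$ be a nonempty open convex subset of a Euclidean space $E$. Let $F\geq0$ be a smooth convex function on $\Omega$ which tends to $\infty$ at each point of $\partial\Omega$. Then for $t>0$ the map $x\mapsto\nabla F(x)+tx$ is a diffeomorphism $\Omega\to E$.
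\end{lemma}

\begin{proof}
The differential is positive definite. For each $y\in E$ the function $F(x)+t|x|^2/2-\langle x,y\rangle$ is strictly convex, and tends to $\infty$ as $x$ leaves the compact subsets of $\Omega$. So it has exactly one critical point.
\end{proof}

\begin{lemma}\label{system}
Let $(Q_{ij})_{i,j\in I}$ be a positive definite symmetric matrix, let $\eta\in[0,1]^I$, and let $w\in\R^I$. The system
\[
\eta_iz_i=(1-\eta_i)\Big(w_i-\sum_jQ_{ij}z_j\Big),\qquad i\in I,
\]
has a unique solution $z$, which depends smoothly on $(Q,\eta,w)$.
\end{lemma}

\begin{proof}
Suppose $w=0$. If $\eta_i=1$ then $z_i=0$, and otherwise $(Qz)_i=-\eta_iz_i/(1-\eta_i)$. Hence $\langle Qz,z\rangle\leq0$, so $z=0$. Thus the matrix of the system is invertible.
\end{proof}

\subsection{Cutoff functions}\label{cutoffs}

Given $\delta>0$, fix a smooth function $\chi:(-\infty,\delta)\to[0,\infty)$ which vanishes on $(-\infty,0]$, has $\chi''>0$ on $(0,\delta)$, and tends to $\infty$ at $\delta$. Then $\chi'$ is positive on $(0,\delta)$ and tends to $\infty$ at $\delta$.

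Fix also a smooth $\eta:\R\to[0,1]$ which equals $1$ on $(-\infty,-\delta/2]$, is positive on $(-\infty,0)$, and vanishes on $[0,\infty)$. For $0<\eps<1$ set
\[
\eta_\eps=\eps+(1-\eps)\eta,\qquad
\lambda_\eps(u)=\int_{-\infty}^u\frac{1-\eta_\eps}{\eta_\eps},\qquad
q_\eps=e^{-\lambda_\eps}.
\]
The function $\lambda_\eps$ is nondecreasing and vanishes on $(-\infty,-\delta/2]$. On $(-\infty,0)$ it converges locally smoothly as $\eps\to0$.

\begin{lemma}\label{cutofflemma}
As $\eps\to0$, the functions $q_\eps$ converge in $C^\infty_{\mathrm{loc}}(\R)$ to a function $q$ which vanishes on $[0,\infty)$.
\end{lemma}

\begin{proof}
By induction, $q_\eps^{(m)}$ equals $q_\eps\eta_\eps^{-m}$ times a fixed polynomial in $\eta_\eps$ and its derivatives. Given $m\geq1$, choose $a<0$ such that $\eta+m|\eta'|\leq1$ on $[a,\infty)$. On this interval
\[
\big(\log(q_\eps\eta_\eps^{-m})\big)'=-\frac{(1-\eps)(1-\eta+m\eta')}{\eta_\eps}\leq0 .
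\]
On $(-\infty,a]$ we have $q_\eps\leq1$, and $\eta_\eps\geq\eta$ is bounded away from zero. Hence $q_\eps\eta_\eps^{-m}\leq C_m$ on $\R$, with $C_m$ independent of $\eps$. So each derivative of $q_\eps$ is bounded uniformly in $\eps$. The functions converge pointwise on $(-\infty,0)$, and $q_\eps\leq C_1\eps$ on $[0,\infty)$. The Arzel\`a--Ascoli theorem finishes the proof.
\end{proof}

\subsection{Some Lie theory}\label{lie}

We follow \cite{Kna}. Let $G$ and $K$ be as in Theorem \ref{free}. Let $\theta$ be the Cartan involution, and give $\g=\mathfrak k\oplus\p$ the associated inner product. For $x\in\p$ the operator $\ad x$ is symmetric and anticommutes with $\theta$. We write $gx$ for $\operatorname{Ad}(g)x$ when $g\in K$.

Fix a maximal abelian subspace $\mathfrak a\subseteq\p$, simple restricted roots $\alpha_1,\ldots,\alpha_r$, and the dual basis $\omega_1,\ldots,\omega_r$ of $\mathfrak a$. Each $x\in\p$ is $K$-conjugate to a unique point $x^+$ of the closed chamber $\mathfrak a^+=\sum\R_{\geq0}\,\omega_i$. By Kostant's convexity theorem \cite{Kos},
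\[
f_i(x):=\langle x^+,\omega_i\rangle=\max_{g\in K}\langle gx,\omega_i\rangle ,
\]
so $f_i$ is a convex $K$-invariant function on $\p$. The sets
\[
\p_J=K\cdot\Big\{\sum_{i\in J}s_i\omega_i: s_i>0\Big\},\qquad J\subseteq\{1,\ldots,r\},
\]
are submanifolds which partition $\p$. We call them the \emph{strata} of $\p$. The tangent space of $\p_J$ at $y=\sum_{i\in J}s_i\omega_i$ is spanned by $[\mathfrak k,y]$ and the $\omega_i$ with $i\in J$.

\subsection{Smooth invariant functions}

The following combines the theorem of Schwarz \cite{Sch} with the first fundamental theorem of invariant theory \cite{Wey}.

\begin{theorem}\label{schwarz}
Let $L_m=\U_m$, or let $L_m=\SU_m$ and $d<m$. Every $L_m$-invariant smooth function of $(X,y)\in\F^{m\times d}\times\R^l$ is a smooth function of $(X^*X,y)$.
\end{theorem}

\section{Construction of the model action on $K\times\mathcal U$}\label{model1}

In this section we degenerate the action of $G$ on itself to an infinitesimal action with many first integrals.

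Identify $\mathfrak a^*$ with $\mathfrak a$. Fix $\delta>0$ with $\delta\sum_j|\langle\alpha_i,\alpha_j\rangle|<1$ for all $i$, and take cutoff functions as in Section \ref{cutoffs}. Set
\[
\rho=\sum_i\omega_i,\qquad u_i=f_i-\langle\rho,\omega_i\rangle,\qquad
\mathcal U=\{x\in\p:u_i(x)<\delta\text{ for all }i\}.
\]
The set $\mathcal U$ is open, bounded, convex and $K$-invariant.

\subsection{Slices}

Fix $x_0\in\mathfrak a^+\cap\mathcal U$, and let $I=\{i:u_i(x_0)>-\delta\}$. Let $\mathfrak l$ be the centralizer in $\g$ of $\{\omega_i\}_{i\in I}$. Let $\mathfrak n$ be the sum of the positive root spaces not contained in $\mathfrak l$. Then $\mathfrak l$ normalizes $\mathfrak n$, and $\p=(\mathfrak l\cap\p)\oplus(1-\theta)\mathfrak n$.

\begin{lemma}\label{slice}
There is a neighborhood $\mathcal S\subseteq\mathcal U$ of $x_0$ in $\mathfrak l\cap\p$ such that for all $x\in\mathcal S$:
\begin{enumerate}
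\item $\ad x$ is positive definite on $\mathfrak n$, and the action map $K\times\mathcal S\to\p$ is a submersion;
\item for $i\in I$ we have $f_i(x)=\langle x,\omega_i\rangle$, the function $f_i$ is smooth near $x$ in $\p$, and $\nabla f_i(x)=\omega_i$;
\item for $i\notin I$ we have $u_i(x)<-\delta/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $x_0-\rho=\sum_ju_j(x_0)\alpha_j$, and $\langle\alpha_i,\alpha_j\rangle\leq0$ for $i\neq j$. So for $i\in I$,
\[
\alpha_i(x_0)=1+\sum_ju_j(x_0)\langle\alpha_i,\alpha_j\rangle\geq1-\delta\sum_j|\langle\alpha_i,\alpha_j\rangle|>0 .
\]
Thus $\ad x_0$ is positive definite on $\mathfrak n$, and so is $\ad x$ for $x\in\mathfrak l\cap\p$ near $x_0$. Since $[x,(1+\theta)N]=(1-\theta)[x,N]$, the tangent space of the orbit $Kx$ contains $(1-\theta)\mathfrak n$. This proves (1), and (3) holds by continuity.

Some element $h$ of the connected group with Lie algebra $\mathfrak l\cap\mathfrak k$ takes $x$ to a point of $\mathfrak a$ where $\alpha_j\geq0$ for all $j\notin I$. As $h$ preserves $\mathfrak n$, (1) gives $\alpha_i(hx)>0$ for $i\in I$. So $hx=x^+$. Since $h$ fixes $\omega_i$ for $i\in I$, we get $f_i(x)=\langle x,\omega_i\rangle$. By (1) and $K$-invariance, $f_i$ is smooth near $x$ and its differential vanishes on $(1-\theta)\mathfrak n$. This proves (2).
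\end{proof}

The sets $K\mathcal S$ cover $\mathcal U$. Hence the formulas
\[
c=\sum_i\chi'(u_i)\nabla f_i,\qquad
\Lambda_\eps(x)=x+\sum_i\lambda_\eps(u_i(x))\nabla f_i(x)
\]
define smooth $K$-equivariant maps $\mathcal U\to\p$. The map $c$ is the gradient of the convex function $\sum_i\chi(u_i)$. The map $\Lambda_\eps$ is the identity plus the gradient of a convex function, so it is a local diffeomorphism.

At $x\in\mathcal S$, each $v\in\p$ can be written uniquely as $v=v_0+[x,Z]$, with $v_0\in\mathfrak l\cap\p$ and $Z\in(1+\theta)\mathfrak n$. By Lemma \ref{slice} and equivariance,
\begin{align}
dc(v)&=\sum_{i\in I}\chi''(u_i)\langle v_0,\omega_i\rangle\omega_i+\sum_{i\in I}\chi'(u_i)[\omega_i,Z],\label{dc}\\
d\Lambda_\eps(v)&=v_0+\sum_{i\in I}\lambda_\eps'(u_i)\langle v_0,\omega_i\rangle\omega_i+[\Lambda_\eps(x),Z].\label{dLambda}
\end{align}

\subsection{The limit action}

\begin{proposition}\label{modelprop1}
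There is an infinitesimal action of $\g$ on $K\times\mathcal U$ such that:
\begin{enumerate}
\item $\mathfrak k$ generates the left translations of the first factor;
\item each $Y^\#$ is invariant under the $K$-action $h\cdot(g,x)=(gh^{-1},hx)$;
\item each $Y^\#$ annihilates the function $(g,x)\mapsto c(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $(g,x)\mapsto g\exp\Lambda_\eps(x)$ is a local diffeomorphism $K\times\mathcal U\to G$. It takes the two $K$-actions in (1) and (2) to left and right translation. So the generators of left translation on $G$ pull back to an infinitesimal action $Y_\eps^\#$ satisfying (1) and (2).

We show that $Y^\#_\eps$ converges locally smoothly as $\eps\to0$. By the two $K$-symmetries and Lemma \ref{slice}(1), it is enough to do this for $Y\in\p$ at the points $(1,x)$ with $x\in\mathcal S$. Write $Y^\#_\eps(1,x)=(\kappa,v)\in\mathfrak k\times\p$ and $\zeta=\Lambda_\eps(x)$. The formula for the differential of $\exp$ gives
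\[
Y=\kappa+\frac{e^{\ad\zeta}-1}{\ad\zeta}\,d\Lambda_\eps(v).
\]
Separating the components in $\p$ and in $\mathfrak k$, we obtain
\begin{equation}\label{polar}
d\Lambda_\eps(v)=\frac{\ad\zeta}{\sinh\ad\zeta}\,Y,\qquad \kappa=-\tanh\Big(\frac{\ad\zeta}2\Big)Y .
\end{equation}

Write $Y=Y_0+(1-\theta)N$ with $Y_0\in\mathfrak l\cap\p$ and $N\in\mathfrak n$. Put $q_i=q_\eps(u_i(x))$ and $\eta_i=\eta_\eps(u_i(x))$. On $\mathfrak l$ we have $\ad\zeta=\ad x$. On $\mathfrak n$ let $R=e^{-\ad\zeta}$. The space $\mathfrak n$ is a sum of $\ad x$-invariant subspaces on which each $\ad\omega_i$, $i\in I$, is a non-negative integer $m_i$. On such a subspace
\begin{equation}\label{R}
R=\Big(\prod_{i\in I}q_i^{m_i}\Big)e^{-\ad x}.
\end{equation}
With $v=v_0+[x,Z]$ as above, \eqref{dLambda} and \eqref{polar} give
\begin{align}
\kappa&=-\tanh\Big(\frac{\ad x}2\Big)Y_0-(1+\theta)(1-R)(1+R)^{-1}N,\label{kappa}\\
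Z&=(1+\theta)\,2R(1-R^2)^{-1}N,\label{Z}\\
v_0&=\frac{\ad x}{\sinh\ad x}Y_0-\sum_{i\in I}z_i\omega_i,\notag
\end{align}
where $z_i=\lambda_\eps'(u_i)\langle v_0,\omega_i\rangle$. Since $\lambda_\eps'=(1-\eta_\eps)/\eta_\eps$ and $[x,\omega_i]=0$, the numbers $z_i$ solve
\begin{equation}\label{zsystem}
\eta_iz_i=(1-\eta_i)\langle v_0,\omega_i\rangle
=(1-\eta_i)\Big(\langle Y,\omega_i\rangle-\sum_{j\in I}\langle\omega_i,\omega_j\rangle z_j\Big).
\end{equation}

Now treat $(q_i)$ and $(\eta_i)$ as independent variables in $[0,1]^I$. By \eqref{R}, the operator $R$ is polynomial in the $q_i$, and $\|R\|<1$ by Lemma \ref{slice}(1). By Lemma \ref{system}, the system \eqref{zsystem} has a unique solution, which is smooth in the $\eta_i$. So $(\kappa,v)$ is a smooth function of $(x,(q_i),(\eta_i))\in\mathcal S\times[0,1]^I\times[0,1]^I$. By Lemma \ref{cutofflemma}, the fields $Y_\eps^\#$ converge locally smoothly to an infinitesimal action $Y^\#$ satisfying (1) and (2). The limit is given by the same formulas, with $q_i=q(u_i(x))$ and $\eta_i=\eta(u_i(x))$.

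Suppose $u_i(x)\geq0$, so that $q_i=\eta_i=0$ in the limit. Then \eqref{zsystem} gives $\langle v_0,\omega_i\rangle=0$. By \eqref{R}, the operator $R$ vanishes on the subspaces with $m_i>0$, so \eqref{Z} gives $[\omega_i,Z]=0$. We have shown that
\begin{equation}\label{frozen}
u_i(x)\geq0\quad\Longrightarrow\quad\langle v_0,\omega_i\rangle=0\ \text{ and }\ [\omega_i,Z]=0 .
\end{equation}
Only indices with $u_i(x)>0$ contribute to \eqref{dc}. Hence $dc(v)=0$, which proves (3).
\end{proof}

\section{Construction of the extension for free actions}\label{ext1}

In this section we prove Theorem \ref{free} in a more general form.

\begin{theorem}\label{transverse}
Let $K$ act smoothly on a closed manifold $M$. Suppose there is a smooth equivariant map $\sigma:M\to\p$ which is transverse to all the strata. Then the action extends to a smooth action of $G$ with no invariant probability measure.
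\end{theorem}

\subsection{Deformation of the manifold}

For $0\leq t\leq1$ set
\[
M_t=\{(x,m)\in\mathcal U\times M: c(x)+tx=\sigma(m)\},
\]
with the diagonal action of $K$.

\begin{lemma}\label{deform1}
$M_0$ is a closed submanifold of $\mathcal U\times M$, and it is $K$-equivariantly diffeomorphic to $M$.
\end{lemma}

\begin{proof}
By Lemma \ref{convex}, the map $x\mapsto c(x)+tx$ is a diffeomorphism $\mathcal U\to\p$ for $t>0$. So for $t>0$ the equation defining $M_t$ is regular, and the projection $M_t\to M$ is an equivariant diffeomorphism.

Let $(x,m)\in M_0$. We may assume $x\in\mathfrak a^+$. Then $c(x)\in\p_J$, where $J=\{i:u_i(x)>0\}$. The image of $d_xc$ contains $[\mathfrak k,c(x)]$ by equivariance, and it contains $\omega_i$ for $i\in J$ by \eqref{dc}. So it contains the tangent space of $\p_J$. As $\sigma$ is transverse to $\p_J$, the equation is regular for $t=0$ as well.

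Thus $\mathcal M=\bigcup_tM_t\times\{t\}$ is a manifold on which $t$ is a submersion. For $x\in\mathfrak a^+\cap\mathcal U$ we have $\alpha_i(c(x)+tx)\geq\chi'(u_i(x))$. Since $\sigma$ is bounded, there is $\delta'<\delta$ with $u_i\leq\delta'$ on $\mathcal M$ for all $i$. So $\mathcal M$ is compact, and Lemma \ref{ehresmann} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transverse}]
By Lemma \ref{deform1} it is enough to extend the action on $M_0$. Consider
\[
\tilde M=\{(g,x,m)\in K\times\mathcal U\times M:c(x)=\sigma(m)\}.
\]
The action $h\cdot(g,x,m)=(gh^{-1},hx,hm)$ is free. The map $(g,x,m)\mapsto(gx,gm)$ identifies its quotient with $M_0$, and takes left translation of $g$ to the diagonal action. By Proposition \ref{modelprop1}, the fields $(Y^\#,0)$ are tangent to $\tilde M$ and descend to $M_0$. By Lemma \ref{integrate}, they generate an action of $G$ which extends that of $K$.

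It remains to exclude invariant measures. By \eqref{frozen}, the fields $Y^\#$ are tangent to the hypersurfaces $\{u_i=0\}$ of $K\times\mathcal U$. So $M_0$ is the union of the $G$-invariant sets
\[
C_0=\{u_i<0\text{ for all }i\},\qquad C_i=\{u_i\geq0\},\quad 1\leq i\leq r.
\]
On $C_0$ the maps $\Lambda_\eps$ converge locally smoothly to a map $\Lambda_0$, and $[g,x,m]\mapsto g\exp(\Lambda_0(x))K$ is a $G$-equivariant map $C_0\to G/K$.

For $i\geq1$, let $Q_i$ be the parabolic subgroup whose Lie algebra $\mathfrak q_i$ is the sum of the non-negative eigenspaces of $\ad\omega_i$. Then $G/Q_i$ is identified with the orbit $K\omega_i$. Define $C_i\to G/Q_i$ by $[g,x,m]\mapsto g\nabla f_i(x)$. By \eqref{frozen}, its derivative along $Y^\#$ at $g=1$, $x\in\mathcal S$, is the class of $\kappa$ modulo $\mathfrak q_i$. Let $N'$ be the component of $N$ in the positive eigenspaces of $\ad\omega_i$. Then $RN'=0$, so \eqref{kappa} gives
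\[
\kappa\equiv-\theta N'\equiv Y\pmod{\mathfrak q_i}.
\]
Hence this map is $G$-equivariant too. Neither $G/K$ nor $G/Q_i$ has an invariant probability measure, so $M_0$ has none.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
For a free action, equivariant maps $M\to\p$ are the sections of the vector bundle $M\times_K\p$ over the manifold $M/K$. By Thom's transversality theorem, some section is transverse to all the submanifolds $M\times_K\p_J$. Theorem \ref{transverse} applies to the corresponding map.
\end{proof}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{example}\label{example}
Every nonzero stratum contains the radial direction. So the inclusion of the unit sphere $S(\p)$ in $\p$ is transverse to all strata, and the linear action of $K$ on $S(\p)$ extends to $G$. The same holds for the diagonal action on $N\times S(\p)$, for any closed $K$-manifold $N$.
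\end{example}

\section{Construction of the model action on matrices}\label{model2}

In this section we degenerate the linear action on $\F^{n\times k}$, where $k\geq1$. The symbols $f_i$, $u_i$, $c$ and $\Lambda_\eps$ are reused for the analogous objects.

\subsection{Spectral functions}

Let $\mathcal H_k$ be the space of Hermitian $k\times k$ matrices, and $\mathcal H_k^+$ the positive semidefinite cone. We write $\tr$ for the real part of the trace, and use the inner product $\tr(BB')$. For $B\in\mathcal H_k$ with eigenvalues $b_1\geq\cdots\geq b_k$, set
\[
f_i(B)=b_1+\cdots+b_i,\qquad u_i=f_i-\sum_{j=1}^i(k+1-j),\qquad u_0=0 .
\]
The function $f_i$ is the maximum of $\tr(\Pi B)$ over orthogonal projections $\Pi$ of rank $i$, so it is convex. Take $\delta=1/5$ in Section \ref{cutoffs}, and set
\[
\mathcal V=\{B\in\mathcal H_k:u_i(B)<\delta\text{ for all }i\},\qquad
\mathcal W=\{A\in\F^{n\times k}:A^*A\in\mathcal V\}.
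\]
If $B\in\mathcal V$ and $u_i(B)>-\delta$, then
\begin{align*}
b_i&=k+1-i+u_i-u_{i-1}>0,\\
b_i-b_{i+1}&=1+2u_i-u_{i-1}-u_{i+1}>0\qquad(i<k).
\end{align*}
So near such a $B$ the spectral projection $\Pi_i$ for the $i$ largest eigenvalues is smooth, and $\nabla f_i=\Pi_i$. Moreover, for any set $I$ of such indices, the matrix
\begin{equation}\label{Q}
Q_{ij}=2\tr(\Pi_i\Pi_jB),\qquad i,j\in I,
\end{equation}
is positive definite. Indeed, its quadratic form is $2\tr(E^2B)$ with $E=\sum z_i\Pi_i$, and $B$ is positive on the range of $E$.

For $A\in\mathcal W$ and $B=A^*A$, define
\[
c(B)=\sum_i\chi'(u_i)\Pi_i,\qquad c_t(A)=c(B)+tB\in\mathcal H_k^+ .
\]
These maps are smooth and $\U_k$-equivariant, and $c_t$ is $\U_n$-invariant. Let $\Pi_i^0$ be the projection onto the first $i$ coordinates. The \emph{strata} of $\mathcal H_k^+$ are the submanifolds consisting of the $\U_k$-conjugates of the matrices $\sum_{i\in J}s_i\Pi_i^0$ with all $s_i>0$, for $J\subseteq\{1,\ldots,k\}$.

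\begin{lemma}\label{ct}
\begin{enumerate}
\item For $t>0$ there is a $\U_n\times\U_k$-equivariant diffeomorphism $\Phi_t:\mathcal W\to\F^{n\times k}$ with $\Phi_t^*\Phi_t=c_t$.
\item For $t\geq0$, the image of $d_Ac_t$ contains the tangent space of the stratum through $c_t(A)$.
\item The map $(A,t)\mapsto c_t(A)$ is proper on $\mathcal W\times[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{convex}, $F_t(B)=c(B)+tB$ is a diffeomorphism $\mathcal V\to\mathcal H_k$. Let
\[
h_t(B)=\Big(t+\sum_i\chi'(u_i)B^{-1}\Pi_i\Big)^{1/2},
\]
where $B^{-1}$ is the inverse of $B$ on the range of $\Pi_i$. This matrix is smooth in $B$, is positive definite, and satisfies $h_tBh_t=F_t(B)$. Set $\Phi_t(A)=A\,h_t(A^*A)$. Its inverse is $A'\mapsto A'h_t(B)^{-1}$, where $B=F_t^{-1}(A'^*A')$.

(2) For $t>0$, part (1) shows that the image contains all matrices $X^*c_t+c_tX$. These form the tangent space to the semidefinite matrices of the same rank as $c_t(A)$, a set which contains the stratum.

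For $t=0$ the stratum is indexed by $J=\{i:u_i>0\}$. By equivariance, the image contains the tangent space of the $\U_k$-orbit. The variation $\dot A=A\sum_{j\in J}z_j\Pi_j$ fixes the projections $\Pi_i$, $i\in J$, and has $\dot u_i=\sum_jQ_{ij}z_j$. Since \eqref{Q} is invertible and $\chi''(u_i)>0$, the image contains every $\Pi_i$ with $i\in J$.

(3) We have $c_t(A)\geq\chi'(u_i)\Pi_i$. So a bound on $c_t(A)$ gives $u_i\leq\delta'<\delta$ for all $i$. These inequalities define a compact subset of $\mathcal W$, because $f_k=\tr(A^*A)$.
\end{proof}

\subsection{The limit action}

\begin{proposition}\label{modelprop2}
There is an infinitesimal action of $\mathfrak{gl}(n,\F)$ on $\mathcal W$ such that:
\begin{enumerate}
\item $Y^\#(A)=YA$ if $Y^*=-Y$;
\item each $Y^\#$ is invariant under right multiplication by $\U_k$;
\item each $Y^\#$ annihilates $c_0$.
\end{enumerate}
\end{proposition}

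\begin{proof}
Let $S=\sum_i\lambda_\eps(u_i)\Pi_i$, a smooth function of $B=A^*A$. Define the $\U_n\times\U_k$-equivariant map $\Lambda_\eps(A)=Ae^S$. We solve
\begin{equation}\label{pull}
d\Lambda_\eps(\dot A)=Y\Lambda_\eps(A)
\end{equation}
for $\dot A$. For $\dot B\in\mathcal H_k$ put $\Xi=-d(e^S)(\dot B)\,e^{-S}$, and let $C=A^*(Y+Y^*)A$. Then \eqref{pull} holds if and only if $\dot A=YA+A\Xi$ for a solution $\dot B$ of
\begin{equation}\label{Bdot}
\dot B=C+\Xi^*B+B\Xi .
\end{equation}
In that case $\dot B$ is the derivative of $A^*A$ along $\dot A$.

We work near a point $A_0$. Let $I=\{i_1<\cdots<i_p\}$ be the set of $i$ with $u_i>-\delta$ at $A_0$. Near $A_0$ only these indices contribute to $S$. The projections $\Pi_i$, $i\in I$, split $\F^k$ orthogonally into $p+1$ blocks, the last possibly zero, which depend smoothly on $A$. We write all $k\times k$ matrices in these blocks. Thus $B=\diag(B_1,\ldots,B_{p+1})$, and for $a<b$ every eigenvalue of $B_a$ exceeds every eigenvalue of $B_b\geq0$. The matrix $S$ is a scalar $s_a$ on the $a$-th block. For $a<b$ put
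\[
q_{ab}=e^{s_b-s_a}=\prod_{a\leq l<b}q_\eps(u_{i_l}),
\]
and put $\eta_i=\eta_\eps(u_i)$.

There is a unique decomposition $\dot B=D+[\Omega,B]$, with $D$ block diagonal and Hermitian, and $\Omega$ skew-Hermitian with zero diagonal blocks. In the direction $\dot B$ we have
\begin{equation}\label{dots}
\dot u_i=\tr(\Pi_iD),\qquad\dot\Pi_i=[\Omega,\Pi_i],\qquad i\in I .
\end{equation}
Hence $\Xi=-E-\Omega+e^S\Omega e^{-S}$, where $E=\sum_{i\in I}z_i\Pi_i$ and $z_i=\lambda'_\eps(u_i)\tr(\Pi_iD)$. For $a<b$ write $\Omega_{ab}=q_{ab}\Theta_{ab}$. Then the block diagonal part of $\Xi$ is $-E$, and
\begin{equation}\label{Xi}
\Xi_{ab}=(1-q_{ab})\Theta_{ab},\qquad \Xi_{ba}=q_{ab}(1-q_{ab})\Theta_{ab}^* .
\end{equation}
Substituting, the $(a,b)$ block of \eqref{Bdot} becomes
\begin{equation}\label{sylvester}
B_a\Theta_{ab}-q_{ab}^2\,\Theta_{ab}B_b=-C_{ab}.
\end{equation}
The block diagonal part of \eqref{Bdot} says that $D$ is the block diagonal part of $C$ minus $2EB$. With $Q$ as in \eqref{Q}, the definition of $z_i$ therefore becomes
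\begin{equation}\label{zsystem2}
\eta_iz_i=(1-\eta_i)\tr(\Pi_iD)=(1-\eta_i)\Big(\tr(\Pi_iC)-\sum_{j\in I}Q_{ij}z_j\Big).
\end{equation}

The operator on the left of \eqref{sylvester} has eigenvalues $\beta-q_{ab}^2\beta'$, where $\beta$ and $\beta'$ are eigenvalues of $B_a$ and $B_b$. As $\beta>\beta'\geq0$, it is invertible for every $q_{ab}\in[0,1]$. By Lemma \ref{system}, the system \eqref{zsystem2} is uniquely solvable for all $\eta_i\in[0,1]$.

So \eqref{pull} has a unique solution $Y_\eps^\#(A)=YA+A\Xi$. Taking $Y=0$ shows that $\Lambda_\eps$ is a local diffeomorphism, so $Y_\eps^\#$ is an infinitesimal action. It satisfies (1) and (2) by equivariance of $\Lambda_\eps$. By \eqref{Xi}, \eqref{sylvester} and \eqref{zsystem2}, the matrices $\Xi$, $D$ and $\Omega$ are smooth functions of $A$ and of the variables $q_{ab},\eta_i\in[0,1]$. By Lemma \ref{cutofflemma}, $Y_\eps^\#$ converges locally smoothly to an infinitesimal action $Y^\#$ satisfying (1) and (2). The derivative of $A^*A$ along $Y^\#$ is $D+[\Omega,B]$, with the limiting values of $D$ and $\Omega$.

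Suppose $u_i\geq0$, with $i=i_l$. In the limit $\eta_i=0$, so \eqref{zsystem2} gives $\tr(\Pi_iD)=0$. Also $q_{ab}=0$ whenever $a\leq l<b$, so $[\Omega,\Pi_i]=0$. By \eqref{dots}, $Y^\#$ annihilates $u_i$ and $\Pi_i$ at such a point. This proves (3).
\end{proof}

\section{Construction of the extension for multiaxial actions}\label{ext2}

Let $L_n$ act on $M$ as in Theorem \ref{axial}, and assume $k\geq1$, since otherwise the action is trivial. We first present $M$ by an equation $A^*A=\pi$ over the orbit space $\bar M=M/L_n$. We then replace $A^*A$ by $c_0(A)$.

\subsection{Charts on the orbit space}

By the slice theorem, $M$ is covered by finitely many invariant open sets of the form
\[
L_n\times_{L_{n-j}}\big(\F^{(n-j)\times(k-j)}\times\R^l\big),
\]
which we call \emph{charts}. We write their points as $[h,X,y]$. The functions $P=X^*X$ and $y$ identify the orbit space of a chart with $\mathcal H^+_{k-j}\times\R^l$. Call a function on an open subset of $\bar M$ \emph{smooth} if its lift to $M$ is smooth. By Theorem \ref{schwarz}, such a function is locally the restriction of a smooth function of $(P,y)\in\mathcal H_{k-j}\times\R^l$.

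On a chart, define the equivariant map
\[
A_0[h,X,y]=h\begin{pmatrix}1_j&0\\0&X\end{pmatrix}\in\F^{n\times k}.
\]

\begin{lemma}\label{covariants}
Every smooth equivariant map from an invariant open subset of a chart to $\F^n$ equals $A_0\phi$ for a unique smooth invariant function $\phi$ with values in $\F^k$.
\end{lemma}

\begin{proof}
Uniqueness holds because $A_0$ has rank $k$ on a dense set. For existence we may multiply by invariant cutoff functions, and so assume the map is defined on the whole chart. Its restriction to $h=1$ is a pair $(F',F'')$ with values in $\F^j\oplus\F^{n-j}$, where $F'$ is invariant and $F''$ is equivariant under $L_{n-j}$.

The function $\operatorname{Re}(w^*F''(X,y))$ is invariant in $(X,w,y)$, with $w\in\F^{n-j}$. It involves $k-j+1$ vectors, which is fewer than $n-j$ when $L_n=\SU_n$ and $k\leq n-2$. By Theorem \ref{schwarz}, it is a smooth function of $X^*X$, $X^*w$, $|w|^2$ and $y$. Differentiating at $w=0$ gives $F''=X\phi''(X^*X,y)$ with $\phi''$ smooth. Take $\phi=(F',\phi'')$.
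\end{proof}

By Lemma \ref{covariants}, on the overlap of two charts the maps $A_0$ differ by right multiplication by a smooth invariant function with values in $\operatorname{GL}(k,\F)$. These functions define a smooth $\F$-vector bundle $\mathcal E\to\bar M$ of rank $k$. The maps $A_0$ glue to linear maps $A(m):\mathcal E_{\bar m}\to\F^n$, where $\bar m$ is the orbit of $m\in M$.

Fix a Hermitian metric on $\mathcal E$, and an orthonormal frame over each chart. Let $\pi(\bar m)=A(m)^*A(m)$. In a chart,
\begin{equation}\label{pi}
A=A_0\gamma,\qquad\pi(P,y)=\gamma^*\begin{pmatrix}1_j&0\\0&P\end{pmatrix}\gamma,
\end{equation}
where $\gamma(P,y)$ is smooth and invertible. Extend $\gamma$ to a smooth invertible function on a neighborhood $\mathcal O$ of $\mathcal H^+_{k-j}\times\R^l$ in $\mathcal H_{k-j}\times\R^l$, and extend $\pi$ by \eqref{pi}. Then on $\mathcal O$,
\begin{equation}\label{positive}
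\pi(P,y)\geq0\iff P\geq0 .
\end{equation}

\begin{lemma}\label{generic}
After composing $A$ with an automorphism of $\mathcal E$, we may assume that in each chart $\pi$ is transverse to all strata of $\mathcal H_k^+$.
\end{lemma}

\begin{proof}
Choose finitely many smooth sections $e_a$ of $\operatorname{End}(\mathcal E)$ which span each fiber over $\R$. For small $\tau=(\tau_a)$ the endomorphism $g_\tau=1+\sum\tau_ae_a$ is invertible. Replacing $A$ by $Ag_\tau$ replaces $\pi$ by $\pi_\tau=g_\tau^*\pi g_\tau$, which again has the form \eqref{pi}.

We claim that $(P,y,\tau)\mapsto\pi_\tau(P,y)$ is a submersion at each point with $P\geq0$. The derivatives in $\tau$ give all matrices $X^*\pi_\tau+\pi_\tau X$, that is, all Hermitian forms whose restriction to $\ker\pi_\tau$ vanishes. By \eqref{pi}, the derivatives in $P$ restrict to arbitrary Hermitian forms on $\ker\pi_\tau$. This proves the claim.

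By \eqref{positive}, only points with $P\geq0$ are mapped to a stratum. By parametric transversality, almost every small $\tau$ works for all of the finitely many charts and strata.
\end{proof}

\subsection{Deformation of the manifold}

For $0\leq t\leq1$ set
\[
M_t=\{(b,A):b\in\bar M,\ A\in\operatorname{Hom}(\mathcal E_b,\F^n),\ A\in\mathcal W,\ c_t(A)=\pi(b)\}.
\]
The conditions are read in an orthonormal frame of $\mathcal E_b$. They do not depend on the frame, by $\U_k$-equivariance. The group $L_n$ acts on $M_t$ by left multiplication of $A$.

\begin{lemma}\label{deform2}
$M_0$ is a closed manifold, and it is $L_n$-equivariantly diffeomorphic to $M$.
\end{lemma}

\begin{proof}
Let $\mathcal M=\bigcup_tM_t\times\{t\}$. It is compact, by Lemma \ref{ct}(3) and compactness of $\bar M$. Since $c_t\geq0$, \eqref{positive} shows that the part of $\mathcal M$ over a chart is the entire solution set
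\[
\{(P,y,A,t)\in\mathcal O\times\mathcal W\times[0,1]:c_t(A)=\pi(P,y)\}.
\]
By Lemmas \ref{ct}(2) and \ref{generic}, this equation is regular for each fixed $t$. So the solution set is a manifold on which $t$ is a submersion. A change of chart has the form
\begin{equation}\label{transition}
(P,y,A,t)\mapsto(P',y',Ao,t),
\end{equation}
where $P'$, $y'$ and $o\in\U_k$ are smooth functions on an open subset of $\bar M$. These extend locally to smooth functions on $\mathcal O$, so the change of chart is smooth. Thus $\mathcal M$ is a compact smooth manifold with boundary, and Lemma \ref{ehresmann} gives $M_0\cong M_1$.

The map $\Phi_1$ of Lemma \ref{ct}(1) identifies $M_1$ with $\{(b,A'):A'^*A'=\pi(b)\}$. The map $m\mapsto(\bar m,A(m))$ sends $M$ smoothly and equivariantly to this manifold. We describe its inverse in a chart. The matrix $A'\gamma^{-1}$ has Gram matrix $\diag(1_j,P)$. So its first $j$ columns are orthonormal, and the others are orthogonal to them. Hence $A'\gamma^{-1}=h\diag(1_j,X)$ with $X^*X=P$, for some $h\in L_n$. This $h$ is unique modulo $L_{n-j}$, and can locally be chosen smoothly. The inverse is therefore the smooth map $(P,y,A')\mapsto[h,X,y]$, and $M_1\cong M$.
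\end{proof}

\begin{proof}[Proof of Theorem \ref{axial}]
In each chart, consider the vector fields $(0,Y^\#)$ on $\mathcal O\times\mathcal W$, for $Y\in\mathfrak{sl}(n,\F)$. By Proposition \ref{modelprop2}(3), they are tangent to $M_0$. They do not move $(P,y)$, and they are $\U_k$-invariant, so the changes of chart \eqref{transition} preserve them. They thus define an infinitesimal action on $M_0$. By Proposition \ref{modelprop2}(1), it extends the generators of the action of $\SU_n$. Lemmas \ref{integrate} and \ref{deform2} finish the proof.
\end{proof}

\section{Actions on homotopy spheres}\label{secspheres}

We use the following result of W.-C. Hsiang and W.-Y. Hsiang.

\begin{theorem}[\cite{HH66}, \cite{HH67}]\label{hsiang}
Let $\SO(n)$ act smoothly on a homotopy sphere of dimension $m<(n-1)^2/4$, with $n\geq11$. Then every orbit is a Stiefel manifold, that is, every stabilizer is conjugate to a standard subgroup $\SO(r)$.
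\end{theorem}

\begin{proof}[Proof of Corollary \ref{spheres}]
Consider a point with stabilizer $\SO(r)$. We have
\[
\dim\SO(r)\geq\dim\SO(n)-m>(n^2-1)/4\geq30,
\]
so $r\geq9$. The slice representation has dimension $m-\dim\SO(n)+\dim\SO(r)$, which is less than $\dim\SO(r)$. For $r\geq9$, the only nontrivial irreducible real representation of $\SO(r)$ of dimension less than $\dim\SO(r)$ is the standard one. So the slice is the sum of $d$ copies of $\R^r$ and a trivial representation, for some $d\geq0$.

The lower bound on stabilizers applies to nearby points as well, so $r-d\geq9$, and the principal stabilizer is $\SO(r-d)$. As $\Sigma$ is connected, $k=n-r+d$ does not depend on the point. Thus the action is $k$-axial with $k\leq n-9$, and Theorem \ref{axial} applies.

For the last assertion, note that an action of $\SL(n,\R)$ which is trivial on $\SO(n)$ is trivial, since $\mathfrak{sl}(n,\R)$ is simple.
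\end{proof}

\begin{proof}[Proof of Corollary \ref{exotic}]
For $z\in\C^n$ write $z^2=z_1^2+\cdots+z_n^2$. Consider the intersections of the hypersurfaces
\[
\{z^2+w^3=0\}\subseteq\C^{n+1},\qquad\{z^2+w_1^3+w_2^{6s-1}=0\}\subseteq\C^{n+2},\quad s\geq1,
\]
with the unit spheres. Let $n\geq3$ be odd. By Brieskorn's theorem \cite{Bri}, the first intersection is the Kervaire sphere of dimension $2n-1$. The others give all homotopy $(2n+1)$-spheres which bound parallelizable manifolds. For $n=3$ these are all the homotopy $7$-spheres.

The group $\operatorname O(n)$ acts on $z\in\C^n=\R^{n\times2}$. At a matrix of rank $j$ the stabilizer is $\operatorname O(n-j)$, and the slice is the sum of $2-j$ copies of $\R^{n-j}$ and a trivial representation. Each of our manifolds is a regular level set of an invariant map, and passing to such a level set only removes trivial summands from the slices. So the actions are $2$-axial. By Theorem \ref{axial}, the actions of $\SO(n)$ extend to $\SL(n,\R)$. The extensions are nontrivial, and they are faithful because $\SL(n,\R)$ is simple with trivial center for odd $n$.
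\end{proof}

\end{document}
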